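\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Emp}[Thm]{}
\numberwithin{equation}{section}

\newcommand{\fq}{\mathbb{F}_q}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\ql}{\mathbb{Q}_{\ell}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cTr}{\mathcal{T}r}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\sm}{\smallsetminus}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Spec}{\operatorname{Spec}}
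\newcommand{\ram}{\operatorname{ram}}

\begin{document}

\title[The Frobenius twist in Deligne's conjecture]
{A sharp bound for the Frobenius twist in Deligne's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deligne's conjecture, proved by Fujiwara and generalized by Varshavsky, expresses the trace of a correspondence over $\fq$, twisted by a large power $\Fr^n$ of Frobenius, as a sum of naive local terms. We prove that the formula holds as soon as $q^n$ exceeds the bidegrees of the correspondence in some projective embedding, or its largest dynamical degree. These bounds are attained in every dimension, and none of the dynamical degrees involved can be left out. They come from a valuative criterion, valid over any algebraically closed field, which also implies Varshavsky's bound.
\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

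Let $c=(c_1,c_2):C\to X\times X$ be a correspondence over $\fq$ with $c_1$ proper and $c_2$ quasi-finite, and let $c^{(n)}=(\Fr^n\circ c_1,c_2)$ be its $n$-th Frobenius twist. Deligne predicted that for large $n$ the set $\Fix(c^{(n)})$ is finite, and that every cohomological correspondence $u$ lifting $c^{(n)}$ satisfies
\[
\Tr(R\Gamma_c(u))=\sum_{y\in\Fix(c^{(n)})}\Tr(u_y),
\]
where $u_y$ is the endomorphism of the stalk. Pink \cite{Pi} deduced this from resolution of singularities, and Fujiwara \cite{Fuj} proved it in general. Varshavsky \cite[Thm.~2.3.2]{Va1} extended it to the case where the conditions on $c_1$ and $c_2$ hold only over an open subset $U$, the complement of $U$ is locally $c$-invariant, and the sheaf vanishes on this complement.

This paper is about how large $n$ must be. The best general bound known to us is Varshavsky's. One first constructs a compactification of $c$ in which the boundary of $U$ is locally invariant. Then $q^n$ has to exceed the ramification of $c_2$ over the points of $U$ and along the boundary. The last number is the nilpotency exponent of an ideal, and it depends on the compactification.

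We give a bound in terms of intersection numbers. Embed $U$ in $\PP^N$ in any way. Let $\Gamma\subset\PP^N\times\PP^N$ run over the closures of the images of the geometric irreducible components of $c^{-1}(U\times U)$, and let $H_1,H_2$ be the two hyperplane classes. Our main result, Theorem \ref{T:main}, says that the trace formula holds, in the generality of \cite{Va1}, as soon as
\[
q^n>(\Gamma\cdot H_1^{j}H_2^{\dim\Gamma-j})\qquad\text{for all }\Gamma\text{ and all }0\le j<\dim\Gamma.
\]
It also holds as soon as $q^n$ exceeds the growth rates $\lambda_j$ of these numbers under iteration of $c$. These are the dynamical degrees, and they do not depend on the embedding. The same bounds then serve for all coverings and subvarieties carrying a compatible correspondence (Corollary \ref{C:tower}).

Both bounds are optimal (Theorem \ref{T:opt}). In every dimension there are correspondences for which the formula holds if and only if $q^n>\max_j\lambda_j$. Moreover, for each index $a$ there are correspondences for which it fails with $q^n\geq(1-o(1))\lambda_a$, while all the other $\lambda_j$ are $o(q^n)$.

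The proof has two independent parts. The first makes no use of Frobenius. Call a real valuation $v$ of a residue field of $C$ an eigenvaluation with multiplier $\rho$, if $v\circ c_2^*=\rho\cdot v\circ c_1^*$. We show by a compactness argument that a correspondence all of whose multipliers are less than $1$ becomes contracting after a blow-up. Varshavsky's theorem on contracting correspondences then gives the trace formula. Since twisting by $\Fr^n$ divides multipliers by $q^n$, the formula holds when $q^n$ exceeds their supremum. This supremum is at most Varshavsky's constant for every compactification, and it can be much smaller than all of these constants.

The second part bounds multipliers by degrees. The difficulty is that the order of a polynomial at an eigenvaluation need not be bounded linearly in its degree. We view the eigenvaluation as a point over a valued field, choose a nearby point of least transcendence degree, and pull it back repeatedly by $c$. If the multiplier exceeded the degrees, a \L ojasiewicz inequality would produce a nearby point of still smaller transcendence degree.

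Several ideas come from earlier work. Limits over blow-ups are the basis of Fujiwara's proof, and conditions on fixed valuations at the boundary occur in the trace formulas for adic spaces of Mieda \cite{Mi} and Abe--Yu \cite{AY}. Blow-ups that separate the two images of a subvariety are used in \cite[Lem.~1.5.4]{Va1} and \cite{Va2}. A different extension of the theorem on contracting correspondences, to transversal fixed points, is given in \cite{Va3}. The term ``eigenvaluation'' is due to Favre and Jonsson \cite{FJ}; for eigenvaluations whose multiplier is the first dynamical degree see also \cite{AX}. Valued difference fields were applied to Frobenius twists by Hrushovski \cite{Hr}. Our \L ojasiewicz inequality is proved by linear projection, in the spirit of \cite{JKS}. The growth of an upper bound for the twist along the iterates of a self-map was studied by Shuddhodan \cite[Ch.~3]{Sh}.

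Section \ref{S:basic} recalls what we need from \cite{Va1}, introduces multipliers and degrees, and states the two geometric results just described. Section \ref{S:main} deduces the trace formula from them and proves optimality. The two geometric results are proved in Sections \ref{S:blowup} and \ref{S:bound}.

\section*{Notation and conventions}

Schemes are separated and of finite type over a field $k$, and $k(\xi)$ is the residue field of a point $\xi$. Whenever sheaves occur, $k$ is algebraically closed and $\ell$ is a prime invertible in $k$. Sheaves are objects of $D^b_{ctf}(X,\Lambda)$, where $\Lambda$ is a finite commutative ring killed by a power of $\ell$, or a finite extension of $\mathbb{Z}_\ell$ or $\ql$. We write $\FF$ for an algebraic closure of $\fq$.

Valuations take values in $\mathbb{R}\cup\{\infty\}$ and are trivial on $k$. The value of an ideal, or of a vector, is the least value of its elements, respectively of its coordinates.

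\section{Basic notions}\label{S:basic}

\subsection{Correspondences and trace maps}

\begin{Emp}{\bf Correspondences.}
(a) A \emph{correspondence} is a morphism $c=(c_1,c_2):C\to X\times X$, and $\Fix(c)$ is the preimage of the diagonal. For an open $U\subset X$ we put $C_U:=c^{-1}(U\times U)$ and write $c|_U:C_U\to U\times U$ for the restriction. A \emph{morphism} $[\pi]:\wt c\to c$ is a pair of maps $\pi:\wt X\to X$ and $\pi^\natural:\wt C\to C$ with $c_i\pi^\natural=\pi\wt c_i$. It is \emph{proper} if both maps are.

(b) A closed subset $Z\subset X$ is \emph{$c$-invariant} if $c_2^{-1}(Z)\subset c_1^{-1}(Z)$ as sets. It is \emph{locally $c$-invariant} if each of its points has an open neighborhood $V\subset X$ such that $Z\cap V$ is $c|_V$-invariant.

(c) The correspondence $c$ is \emph{contracting} near a closed subscheme with ideal $\cI$, if $c_1^*\cI\subset c_2^*\cI\cdot\cO_C$ and $(c_1^*\cI)^m\subset(c_2^*\cI)^{m+1}\cdot\cO_C$ for some $m\geq1$.

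(d) A property holds \emph{near fixed points} if it holds after $C$ is replaced by an open neighborhood of $\Fix(c)$. A locally invariant subset is invariant near fixed points \cite[Lem.~1.5.3]{Va1}. A closed point with finite preimage under $c_2$ is locally invariant \cite[1.5.2]{Va1}.
\end{Emp}

\begin{Emp}\label{E:facts}{\bf Trace maps.}
A \emph{$c$-morphism} is a map $u:c_{2!}c_1^*\cF\to\cF$. It has a trace $\cTr_c(u)\in H^0(\Fix(c),K_{\Fix(c)})$, where $K_{\Fix(c)}$ is the dualizing complex \cite[1.2.2]{Va1}. The restriction of the trace to an open $\beta\subset\Fix(c)$ is denoted by $\cTr_\beta(u)$. If $\beta$ is proper, its integral is the local term $LT_\beta(u)\in\Lambda$. If $Z$ is invariant near fixed points, then $u$ has a restriction $u|_Z$ to a correspondence on $Z$, whose set of fixed points is $\Fix(c)\cap c_2^{-1}(Z)$ \cite[1.5.6]{Va1}. We use the following results.

(a) \cite[Prop.~1.2.5]{Va1} If $[\pi]:\wt c\to c$ is proper and $\wt u$ is a $\wt c$-morphism, then $\cTr_c([\pi]_!\wt u)$ is the push-forward of $\cTr_{\wt c}(\wt u)$.

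(b) \cite[Cor.~1.2.6]{Va1} If $X$ and $C$ are proper, then $\Tr(R\Gamma_c(u))$ is the sum of the $LT_\beta(u)$ over the connected components $\beta$ of $\Fix(c)$.

(c) \cite[Prop.~1.5.10]{Va1} If $Z$ is $c$-invariant and $U=X\sm Z$, then $\cTr_c(u)$ is the sum of the traces of the extensions by zero of $u|_Z$ and of $u|_U$.

(d) \cite[Thm.~2.1.3]{Va1} Suppose that, near fixed points, $c$ is contracting near $Z$. Then every connected component $\beta$ of $\Fix(c)$ which meets $c_2^{-1}(Z)$ is contained in it, and $\cTr_\beta(u)=\cTr_\beta(u|_Z)$.

(e) \cite[1.5.7]{Va1} If $c_2$ is quasi-finite and $y\in\Fix(c)$ is a closed point with image $x\in X$, then $u$ induces an endomorphism $u_y$ of $\cF_x$, and $LT_y(u|_x)=\Tr(u_y)$.
\end{Emp}

\begin{Def}\label{D:adm}
(a) Let $U\subset X$ be open. The pair $(c,U)$ is \emph{admissible} if $c_1:c_1^{-1}(U)\to U$ is proper, $c_2$ is quasi-finite on $C_U$, and $X\sm U$ is locally $c$-invariant.

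(b) Let $(c,U)$ be admissible over an algebraically closed field. If $\cF|_{X\sm U}=0$, a $c$-morphism $u$ on $\cF$ induces an endomorphism $R\Gamma_c(u)$ of $R\Gamma_c(X,\cF)$ \cite[2.3.1]{Va1}. We say that \emph{Deligne's formula holds} for $(c,U)$, if $\Fix(c|_U)$ is finite and all such $\cF$ and $u$ satisfy
\begin{equation}\label{Eq:del}
\Tr(R\Gamma_c(u))=\sum_{y\in\Fix(c|_U)}\Tr(u_y).
\end{equation}
\end{Def}

\begin{Emp}\label{E:comp}{\bf Compactification.}
For every admissible pair $(c,U)$ over an algebraically closed field there is an admissible pair $(\ov c,U)$ with $\ov X$ and $\ov C$ proper and $\ov c|_U=c|_U$, such that every $u$ as above extends by zero to a $\ov c$-morphism without changing either side of \eqref{Eq:del}. See \cite[Lem.~1.5.4 and the proof of Thm.~2.3.2(b)]{Va1}.
\end{Emp}

\subsection{Eigenvaluations}

Here and in the next subsection the field $k$ is arbitrary, unless stated otherwise.

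\begin{Def}
An \emph{eigenvaluation} of $c$ is a pair $(\xi,v)$, where $\xi\in C$ is a point with $c_1(\xi)=c_2(\xi)=:\eta$ and $v$ is a valuation of $k(\xi)$, such that $v\circ c_1^*$ is non-trivial on $k(\eta)$ and
\[
v(c_2^*g)=\rho\cdot v(c_1^*g)\qquad\text{for all }g\in k(\eta)
\]
with a real number $\rho>0$. We call $\rho$ the \emph{multiplier}. We denote by $\rho(c)$ the supremum of all multipliers, with $\rho(c)=0$ if there are none.
\end{Def}

\begin{Emp}\label{E:eig}{\bf First properties.}
(a) If $X$ is a finite union of open subsets $V_\alpha$, then $\rho(c)=\max_\alpha\rho(c|_{V_\alpha})$.

(b) If $[\pi]:\wt c\to c$ is a morphism with $\pi$ quasi-finite, then $\rho(\wt c)\le\rho(c)$. Indeed, a non-trivial valuation stays non-trivial on a subfield of finite index. So an eigenvaluation of $\wt c$ restricts to one of $c$ with the same multiplier.

(c) An eigenvaluation has \emph{center} $y\in C$ if $\Spec k(\xi)\to C$ extends to the valuation ring of $v$ and sends its closed point to $y$. Since $X$ is separated, we then have $c_1(y)=c_2(y)=:x$. For every ideal $I\subset\mathfrak m_x\subset\cO_{X,x}$ which does not vanish at $\eta$, for instance for $I=\mathfrak m_x$, we get
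\begin{equation}\label{Eq:ideal}
v(c_2^*I)=\rho\cdot v(c_1^*I),\qquad 0<v(c_1^*I)<\infty.
\end{equation}
\end{Emp}

\begin{Def}
Let $Z\subset X$ be a closed subset and $U=X\sm Z$. We say that $c$ is \emph{valuatively contracting} near $Z$, if every eigenvaluation of $c|_U$ which has a center in $c_2^{-1}(Z)\subset C$ has multiplier less than $1$.
\end{Def}

By \eqref{Eq:ideal}, a contracting correspondence is valuatively contracting. The following converse is proved in Section \ref{S:blowup}.

\begin{Prop}\label{P:blowup}
Let $k$ be algebraically closed, $C$ reduced, and $Z\subset X$ a $c$-invariant closed subset near which $c$ is valuatively contracting. Put $U=X\sm Z$. Then there is a proper morphism $[\pi]:\wt c\to c$ such that $\pi$ is an isomorphism over $U$, $\pi^\natural$ is an isomorphism over $C_U$, and, near fixed points, $\wt c$ is contracting near the subscheme $\pi^{-1}(Z)$.
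\end{Prop}

\subsection{Degrees}

\begin{Def}\label{D:deg}
Let $V\subset\PP^N$ be a locally closed subscheme, and $b:B\to V\times V$ a correspondence with $b_2$ quasi-finite.

(a) Let $\Gamma\subset\PP^N\times\PP^N$ run over the closures of the images of the irreducible components of $B_{\ov k}$, with their reduced structure. Put
\[
d_j(b):=\max_{\dim\Gamma>j}(\Gamma\cdot H_1^jH_2^{\dim\Gamma-j}),\qquad d(b):=\max_{j\geq0}d_j(b),
\]
where an empty maximum is $0$. Thus $d_j(b)=0$ for $j\geq\dim V$.

(b) For $m\geq1$, let $B_m$ be the scheme of tuples $(y_1,\dots,y_m)$ of points of $B$ with $b_2(y_i)=b_1(y_{i+1})$. The \emph{iterate} $b^m:B_m\to V\times V$ sends such a tuple to $(b_1(y_1),b_2(y_m))$. Its second component is again quasi-finite. Put
\[
\lambda_j(b):=\limsup_{m\to\infty}d_j(b^m)^{1/m},\qquad\lambda(b):=\max_j\lambda_j(b).
\]
\end{Def}

\begin{Rem}
(a) The numbers $\lambda_j(b)$ do not depend on the embedding. Indeed, given two embeddings, let $L$ and $L'$ be the two hyperplane bundles on the closure of $V$ in the product of the projective spaces. For some $a\geq1$ the bundle $L^a\otimes L'^{-1}$ has no base points on $V$. Since $L$ and $L'$ are nef, the numbers $d_j(b^m)$ for $L'$ are at most $a^{\dim V}$ times those for $L$.

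(b) Let $f$ be a dominant self-map of a geometrically integral $V$ of dimension $r$, and let $\lambda_0(f),\dots,\lambda_r(f)$ be its usual dynamical degrees (see \cite{Tr}). For $0\le j<r$ we have $\lambda_j(b)=\lambda_j(f)$ if $b=(f,\Id)$. If $f$ is quasi-finite and $b=(\Id,f)$, then $\lambda_j(b)=\lambda_{r-j}(f)$.
\end{Rem}

The next theorem is proved in Section \ref{S:bound}. It needs no properness assumption.

\begin{Thm}\label{T:bound}
In the situation of Definition \ref{D:deg}, we have $\rho(b)\le d(b^m)^{1/m}$ for every $m\geq1$. In particular, $\rho(b)\le d(b)$ and $\rho(b)\le\lambda(b)$.
\end{Thm}

\section{Main results}\label{S:main}

\subsection{Valuatively contracting correspondences}

In this subsection $k$ is an algebraically closed field of any characteristic.

\begin{Thm}\label{T:local}
Let $Z\subset X$ be a closed subset which is $c$-invariant near fixed points, and suppose that $c$ is valuatively contracting near $Z$. Then $\beta:=\Fix(c)\cap c_2^{-1}(Z)$ is open and closed in $\Fix(c)$, and $\cTr_\beta(u)=\cTr_\beta(u|_Z)$ for every $c$-morphism $u$.
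\end{Thm}

\begin{proof}
We may replace $C$ by an open neighborhood of $\Fix(c)$ with its reduced structure. So we assume that $C$ is reduced and $Z$ is $c$-invariant. Put $U=X\sm Z$; then $C_U=c_1^{-1}(U)$. Let $[\pi]:\wt c\to c$ be as in Proposition \ref{P:blowup}, and let $\wt\beta\subset\Fix(\wt c)$ be the preimage of $\beta$.

By \ref{E:facts}(d), $\wt\beta$ is a union of connected components of $\Fix(\wt c)$. Its complement is therefore closed, and the proper map $\pi^\natural$ sends it onto $\Fix(c|_U)=\Fix(c)\sm\beta$. Hence the closed subset $\beta$ is open.

By \ref{E:facts}(c), and by \ref{E:facts}(a) applied to the embedding of $Z$, it remains to prove that $\cTr_\beta(u)=0$ when $\cF|_Z=0$. In this case $\pi_!\pi^*\cF=\cF$. The sheaves $c_1^*\cF$ and $\wt c_1^{\,*}\pi^*\cF$ are both extensions by zero from $C_U$. So restriction to $C_U$ identifies the $c$-morphisms on $\cF$, and also the $\wt c$-morphisms on $\pi^*\cF$, with the $c|_U$-morphisms on $\cF|_U$. It follows that $u=[\pi]_!\wt u$ for a $\wt c$-morphism $\wt u$ on $\pi^*\cF$. By \ref{E:facts}(a), $\cTr_\beta(u)$ is the push-forward of $\cTr_{\wt\beta}(\wt u)$. The latter is zero by \ref{E:facts}(d), because $\pi^*\cF$ vanishes on $\pi^{-1}(Z)$.
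\end{proof}

\begin{Thm}\label{T:global}
Let $(c,U)$ be an admissible pair. If every eigenvaluation of $c|_U$ has multiplier less than $1$, then Deligne's formula holds for $(c,U)$.
\end{Thm}

\begin{proof}
By \ref{E:comp} we may assume that $X$ and $C$ are proper. By Theorem \ref{T:local} for $Z=X\sm U$, the set $\Fix(c)\sm\Fix(c|_U)$ is a union of connected components of $\Fix(c)$, and their local terms vanish.

Let $y\in\Fix(c|_U)$ be a closed point and $x=c_2(y)$. Apply Theorem \ref{T:local} to $c|_U$ and $Z=\{x\}$. The finite set $\Fix(c)\cap c_2^{-1}(x)$ is open in $\Fix(c)$, so $y$ is isolated. Moreover, $LT_y(u)=LT_y(u|_x)=\Tr(u_y)$ by \ref{E:facts}(e). Thus $\Fix(c|_U)$ is finite, and \eqref{Eq:del} follows from \ref{E:facts}(b).
\end{proof}

\subsection{Frobenius twists}

\begin{Emp}{\bf Notation.}
For a correspondence $c$ over $\fq$, let $c^{(n)}$ be the base change to $\FF$ of $(\Fr^n\circ c_1,c_2)$. Here $\Fr:X\to X$ is the identity on points and the $q$-th power map on functions. If $(c,U)$ is admissible over $\fq$, then every pair $(c^{(n)},U_\FF)$ is admissible. We denote this pair simply by $(c^{(n)},U)$.

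Following \cite[2.2.2]{Va1}, let $\ram(f,Z)$ be the least $e\geq1$ such that the $e$-th power of the nilradical of $f^{-1}(Z)$ is zero. For quasi-finite $f$, let $\ram(f)$ be the maximum of $\ram(f,x)$ over all closed points $x$.
\end{Emp}

\begin{Thm}\label{T:main}
Let $(c,U)$ be an admissible pair over $\fq$, and put $b=c|_U$.

\textup{(a)} Deligne's formula holds for $(c^{(n)},U)$ whenever $q^n>\rho(b)$.

\textup{(b)} Let $U\subset\PP^N$ be a locally closed embedding over $\fq$. Then Deligne's formula holds for $(c^{(n)},U)$ whenever $q^{nm}>d(b^m)$ for some $m\geq1$. In particular, it holds whenever
\[
q^n>d(b)\qquad\text{or}\qquad q^n>\lambda(b).
\]

\textup{(c)} If $X$ and $C$ are proper, then $\rho(b)\le\max\{\ram(b_2),\ram(c_2,X\sm U)\}$.
\end{Thm}

\begin{Rem}
(a) The right-hand side in (c) is the constant of \cite[Thm.~2.3.2(c)]{Va1}. So that bound follows from part (a).

(b) If $U$ is not quasi-projective, cover it by finitely many quasi-projective open subsets $V_\alpha$. By \ref{E:eig}(a), the proof below shows that the largest of the bounds for the $b|_{V_\alpha}$ will do.

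(c) Local invariance of $X\sm U$ is meant here with neighborhoods defined over $\fq$, as in \cite{Va2}. Parts (a) and (b) use it only through the local $c^{(n)}$-invariance of $(X\sm U)_\FF$, which is also how it is used in \cite{Va1}.
\end{Rem}

\begin{proof}[Proof of Theorem \ref{T:main}]
(a) Let $(\xi,v)$ be an eigenvaluation of $b^{(n)}$ with multiplier $\mu$, and let $\xi_0$ be the image of $\xi$ in $C_U$. Then $c_1(\xi_0)=c_2(\xi_0)=:\eta_0$, and for $g\in\fq(\eta_0)$ we have
\[
v(c_2^*g)=\mu\cdot v\big((c_1^*g)^{q^n}\big)=\mu q^n\cdot v(c_1^*g).
\]
The valuation $v\circ c_2^*$ is non-trivial on $\FF(c_2(\xi))$, which is algebraic over $\fq(\eta_0)$. So it is non-trivial on $\fq(\eta_0)$. Hence $\mu q^n$ is a multiplier of $b$, and $\mu\le\rho(b)/q^n<1$. Now apply Theorem \ref{T:global}.

(b) Combine (a) with Theorem \ref{T:bound}.

(c) Let $e$ be the maximum in question. An eigenvaluation of $b$ has a center $y\in C$; put $x=c_1(y)=c_2(y)$. Let $I\subset\cO_{X,x}$ be the ideal of $X\sm U$ if $x\notin U$, and let $I=\mathfrak m_x$ otherwise. We claim that $(c_1^*I)^e\subset c_2^*I\cdot\cO_{C,y}$.

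If $x\notin U$, then $c_1^*I$ lies in the radical of $c_2^*I\cdot\cO_{C,y}$ by local invariance, and the claim follows. For $x\in U$, consider the locus of points of $C_U$ at which the maximal ideal of the local ring of the geometric fiber of $b_2$ has zero $e$-th power. It is constructible and contains all closed points. So it contains $y$, which again gives the claim. By \eqref{Eq:ideal}, the multiplier is at most $e$.
\end{proof}

The bound is uniform in iterates, in subvarieties and in towers of coverings.

\begin{Cor}\label{C:tower}
Let $b$ be a correspondence on a quasi-projective scheme $V$ over $\fq$ with $b_2$ quasi-finite, and let $m\geq1$. Let $(c,U)$ be any admissible pair over $\fq$ with a morphism $c|_U\to b^m$ for which $U\to V$ is quasi-finite. Then Deligne's formula holds for $(c^{(n)},U)$ whenever $q^n>\lambda(b)^m$.
\end{Cor}

\begin{proof}
By \ref{E:eig}(b) and Theorem \ref{T:bound}, we have $\rho(c|_U)\le\rho(b^m)\le\lambda(b^m)\le\lambda(b)^m$. Now apply Theorem \ref{T:main}(a).
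\end{proof}

\begin{Ex}\label{Ex:etale}
Let $f$ be an \'etale self-map of $U=X$ and $c=(\Id,f)$. By \eqref{Eq:ideal} for $I=\mathfrak m_x$, an eigenvaluation with a center in $U$ has multiplier $1$.

(a) Let $U=\Aff^r$. For an eigenvaluation with no center, the least value of a coordinate is negative. Applying $f^m$ multiplies this value by $\rho^m$, so $\rho^m\le\deg f^m$. Hence Deligne's formula holds for $q^n>\lambda_1(f)$. For example, if $f$ is an automorphism, then the equation $f(x)=\Fr^n(x)$ has exactly $q^{nr}$ solutions for all such $n$.

(b) Let $U=\mathbb{G}_m^2$ and $f(x_1,x_2)=(x_1^sx_2^{-t},x_1^tx_2^s)$, where $t\neq0$ and $s^2+t^2$ is prime to $q$. The matrix of $f$ has no real eigenvalue. So every eigenvaluation has $v(x_1)=v(x_2)=0$, hence a center in $U$. Therefore Deligne's formula holds for all $n\geq1$.

In contrast, $e:=\ram(\ov c_2,\ov X\sm U)$ is at least $\sqrt{s^2+t^2}$ for every compactification $\ov c$ of $c$. Indeed, let $h(z)$ be the order of contact of $z\in U(\FF((\tau)))$ with $\ov X\sm U$. This subset is $\ov c$-invariant, so $h(f(z))\le e\,h(z)$. On the other hand, $h(z)$ is at least a positive constant times $\max_i|\operatorname{ord}_\tau z_i|$, because the $x_i^{\pm1}$ have poles of bounded order. For $z=(\tau,1)$ this maximum grows like $(s^2+t^2)^{m/2}$ along the orbit $f^m(z)$.
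\end{Ex}

\subsection{Optimality}

In this subsection $\Lambda=\ql$, and degrees refer to the standard embedding $\Aff^r\subset\PP^r$.

\begin{Thm}\label{T:opt}
Fix $q$ and $r\geq1$.

\textup{(a)} For every $D\geq2$ there is a finite self-map $f$ of $\Aff^r$ over $\fq$, which is an automorphism if $r\geq2$, with the following properties. The correspondence $c=(\Id,f)$ has $d(c)=\lambda(c)=D$, and for $n\geq1$ Deligne's formula holds for $(c^{(n)},\Aff^r)$ if and only if $q^n>D$.

\textup{(b)} Let $0\le a<r$ and $q^n>r$. There is an admissible pair $(c,U)$ over $\fq$, with $U$ open in $\Aff^r$, such that Deligne's formula fails for $(c^{(n)},U)$, although
\[
\lambda_a(c|_U)\le q^n+2r+1,\qquad
\lambda_j(c|_U)\le(2r+1)(q^n+1)^{1-1/r}\quad(j\neq a).
\]
\end{Thm}

Letting $n\to\infty$ in (b), we see that a condition of the form $q^n>\max_j\kappa_j\lambda_j(c|_U)$, with constants $\kappa_0,\dots,\kappa_{r-1}$, is sufficient in dimension $r$ only if every $\kappa_j$ is at least $1$.

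\begin{proof}
(a) The ``if'' part will follow from Theorem \ref{T:main}(b). For the converse we put $Q=q^n$ and take the constant sheaf, with $u$ the trace map of the finite flat morphism $f$. The left-hand side of \eqref{Eq:del} is then $Q^r$.

For $r=1$ let $f(x)=x^D$, so that $d(c)=\lambda(c)=D$. If $Q=D$, the set of fixed points is infinite. If $Q<D$, all naive local terms are positive integers, and the one at the origin is already $D$.

For $r\geq2$ let $f(x_1,\dots,x_r)=(x_2,\dots,x_r,x_1+x_r^D)$. The graph of $f$ is a hypersurface of degree $D$ in $\Aff^{r+1}$, and both projections are linear. So $d_j(c)\le D$ for all $j$. Degrees of dominant rational self-maps of $\PP^r$ are submultiplicative, and $\deg f^m=D^m$. Hence $d(c)=\lambda(c)=D$. The fixed points of $c^{(n)}$ correspond to the roots of the separable polynomial $t^{Q^r}-t^{DQ^{r-1}}-t$, and each contributes $1$. There are $DQ^{r-1}$ of them if $Q<D$, and there is one if $Q=D$. In neither case is their number $Q^r$.

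(b) {\bf Construction.} Put $D=q^n+1$. Put $\epsilon=0$ if $a=0$, and $\epsilon=1$ otherwise. Let $C\subset\Aff^{r+1}$ be the hypersurface defined by
\[
R(x_0,\dots,x_r)=x_r^2+x_a^D+\sum_{i=a+1}^r(1+\epsilon x_0^i)\,x_i.
\]
Let $X=\Aff^r$, $c_1=(x_0,\dots,x_{r-1})$ and $c_2=(x_1,\dots,x_r)$. Let $Z\subset X$ be the subspace where the last $r-a$ coordinates vanish, and $U=X\sm Z$.

The map $c_1$ is finite. On $c_2^{-1}(Z)$ we have $x_{a+1}=\dots=x_r=0$, hence $x_a=0$; so $Z$ is $c$-invariant. Over each point of $U$, the fiber of $c_2$ is defined by a non-constant polynomial in $x_0$. Thus $c_2$ is quasi-finite and flat over $U$, and $(c,U)$ is admissible.

Let $\cF$ be the extension by zero of the constant sheaf on $U$. For each $n'$, the trace map of $c_2:C_U\to U$ \cite[XVII, 6.2.3]{SGA4} defines a $c^{(n')}$-morphism $u$ on $\cF$. Its naive local term at $y$ is the multiplicity of $y$ in its fiber under $c_2$.

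{\bf Failure of the formula.} Let $n'\geq n$ and $Q=q^{n'}$. The fixed points of $c^{(n')}$ over $U$ are the points $(t_0,t_0^Q,\dots,t_0^{Q^r})$, where $t_0$ is a non-zero root of
\[
G(t)=R(t,t^Q,\dots,t^{Q^r}).
\]
The fiber of $c_2$ through such a point is defined by $R(t,t_0^Q,\dots,t_0^{Q^r})$, which is congruent to $G$ modulo $(t-t_0)^Q$. Its order at $t_0$ is less than $Q$: for $a>0$ it has degree at most $r$, and for $a=0$ the root $t_0$ is simple because $D$ is prime to $q$. Hence the naive local term is the order of $G$ at $t_0$. Since $r<Q$, $D<2Q$ and $D\neq Q$, the right-hand side of \eqref{Eq:del} equals
\[
\deg G-\operatorname{ord}_0G=2Q^r-Q^a\min(D,Q).
\]

The compactly supported cohomology of $U=\Aff^a\times(\Aff^{r-a}\sm0)$ consists of $\ql(-r)$ in degree $2r$ and $\ql(-a)$ in degree $2a+1$. So the left-hand side equals $\alpha Q^r-\alpha'Q^a$ with $\alpha,\alpha'$ independent of $n'$. The formula holds for large $n'$, whence $\alpha=2$ and $\alpha'=D$. For $n'=n$ we have $Q=D-1$, and the two sides differ by $Q^a$.

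{\bf Degrees.} The source of $(c|_U)^m$ has pure dimension $r$. It is open in the subscheme of $\Aff^{m+r}$ defined by $R(x_i,\dots,x_{i+r})=0$ for $0\le i<m$. Add $j$ general affine-linear equations in $x_0,\dots,x_{r-1}$, and $r-j$ such equations in $x_m,\dots,x_{m+r-1}$. Then $d_j((c|_U)^m)$ is at most the number of isolated solutions, counted with multiplicity. By B\'ezout's theorem in $(\PP^1)^{m+r}$, this number is at most the sum, over all bijections from equations to variables, of the products of the corresponding partial degrees.

Let $e_s$ be the degree of $R$ in $x_s$. Then $e_a=D$ and $\sum_{s\neq a}e_s\le2r$. A bijection with non-zero product matches the $i$-th equation $R=0$ with a variable $x_{i+s_i}$, where $0\le s_i\le r$, and it contributes $\prod_ie_{s_i}$. At most $r!$ bijections give the same sequence $(s_i)$. Summing the indices of all variables gives $\sum_is_i=jm+O(1)$, with an error depending only on $r$. So for each real $T>0$, the whole sum is at most a constant independent of $m$ times $(\sum_se_sT^{s-j})^m$. Therefore
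\[
\lambda_j(c|_U)\le\sum_{s=0}^re_sT^{s-j}.
\]
The stated bounds follow on taking $T=1$ for $j=a$, $T=D^{1/r}$ for $j>a$, and $T=D^{-1/r}$ for $j<a$.
\end{proof}

\begin{Rem}
Theorem \ref{T:opt} shows that our bounds are optimal as bounds in terms of degrees. For a particular correspondence the formula may hold for smaller $n$, as in Example \ref{Ex:etale}(b). We do not claim that it fails whenever $q^n\le\rho(c|_U)$.
\end{Rem}

\section{Construction of a contracting model}\label{S:blowup}

This section contains the proof of Proposition \ref{P:blowup}, whose notation and assumptions we keep.

\subsection{A compactness argument}

\begin{Emp}{\bf Charts.}
A \emph{chart} is a pair of affine open subsets $\Spec A\subset X$ and $\Spec R\subset c^{-1}(\Spec A\times\Spec A)$. Fix finitely many charts such that the sets $\Spec R$ cover $\Fix(c)$.

For a given chart, let $I\subset A$ be the ideal of $Z$. Consider maps $w:R\to[0,\infty]$ such that $w(0)=\infty$, $w(k^\times)=0$, $w(fg)=w(f)+w(g)$ and $w(f+g)\geq\min(w(f),w(g))$. Put $w_i=w\circ c_i^*$, and let $\mathcal S$ be the set of those $w$ for which
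\[
w_1(I)\le w_2(I)=1.
\]
The functions $w\mapsto w_i(I)$ are continuous, being minima over a finite set of generators. So $\mathcal S$ is closed in $[0,\infty]^R$, hence compact. Since $Z$ is $c$-invariant, a power of $c_1^*I$ lies in $c_2^*I\cdot R$. Thus $w_1(I)>0$ on $\mathcal S$.
\end{Emp}

\begin{Lem}\label{L:sep}
For each chart there are finitely many pairs $(g,s)$, with $g\in A$ and $s$ a positive integer, such that for every $w\in\mathcal S$ one of these pairs has $s$ strictly between $w_1(g)/w_1(I)$ and $w_2(g)/w_2(I)$.
\end{Lem}

\begin{proof}
For a fixed pair the condition on $w$ is open. By compactness it is enough to find a pair for each single $w\in\mathcal S$.

Suppose that the two ratios agree for all $g\in A$. Then the prime ideal $\xi=w^{-1}(\infty)$ has the same image under $c_1$ and $c_2$. This image lies in $U$, as $w_2(I)<\infty$. So $w$ induces an eigenvaluation of $c|_U$. It has a center in $c_2^{-1}(Z)$, and its multiplier is $1/w_1(I)\geq1$. This contradicts our assumption.

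Hence the two ratios differ for some $g$, and a positive rational number $s/s'$ lies strictly between them. The pair $(g^{s'},s)$ has the required property.
\end{proof}

\subsection{The blow-up}

\begin{Emp}{\bf Construction.}
Let $\cI$ be the ideal sheaf of $Z$. For each chart and each pair $(g,s)$ of Lemma \ref{L:sep}, extend the ideal $(g)+I^s\subset A$ to a coherent ideal on $X$ containing $\cI^s$. Let $\pi:\wt X\to X$ be the blow-up of the product of $\cI$ and all these ideals. It is an isomorphism over $U$, and it makes each factor invertible. In particular, $\wt Z:=\pi^{-1}(Z)$ is a Cartier divisor.

Let $C'$ be the reduced closure of $C_U$ in $C\times_{X\times X}(\wt X\times\wt X)$, and let $C^\nu$ be its normalization. Let $\wt C$ be the normalization of $C'$ in $C_U$, that is, the spectrum of the integral closure of $\cO_{C'}$ in the direct image of $\cO_{C_U}$. We have finite maps $C^\nu\to\wt C\to C'$. This defines a correspondence $\wt c:\wt C\to\wt X\times\wt X$ and a proper morphism $[\pi]:\wt c\to c$, with $\pi^\natural$ an isomorphism over $C_U$.

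Since $C_U$ is dense in $C'$, the two pullbacks of $\wt Z$ to $C^\nu$ are Cartier divisors. Let $m_1(E)$ and $m_2(E)$ be their multiplicities along a prime divisor $E\subset C^\nu$. Call $E$ \emph{bad} if $m_2(E)>0$ and $m_1(E)\le m_2(E)$. There are only finitely many bad divisors.
\end{Emp}

\begin{Lem}\label{L:bad}
The image in $\wt C$ of a bad divisor does not meet $\Fix(\wt c)$.
\end{Lem}

\begin{proof}
Suppose that a point of a bad divisor $E$ maps to $\wt y\in\Fix(\wt c)$, and put $\wt x=\wt c_1(\wt y)=\wt c_2(\wt y)$. The image of $\wt y$ in $C$ lies in one of our sets $\Spec R$, and hence so does the image of the generic point of $E$. Then $w=\operatorname{ord}_E/m_2(E)$ belongs to $\mathcal S$. Let $(g,s)$ be the pair which Lemma \ref{L:sep} provides for $w$.

Let $t$ be an equation of $\wt Z$ at $\wt x$. The ideal $(g,t^s)$ is invertible, so one of $g$ and $t^s$ divides the other on a neighborhood of $\wt x$. Both projections send the generic point of $E$ into this neighborhood. Hence either $w_i(g)\le s\,w_i(I)$ for both $i$, or $w_i(g)\geq s\,w_i(I)$ for both $i$. This contradicts the choice of $(g,s)$.
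\end{proof}

\begin{Emp}{\bf End of the proof of Proposition \ref{P:blowup}.}
Let $W\subset\wt C$ be the complement of the images of the bad divisors. By Lemma \ref{L:bad}, it is an open neighborhood of $\Fix(\wt c)$. Choose $m\geq1$ with $m\geq m_2(E)$ for all $E$. Every prime divisor which is not bad satisfies
\[
m\cdot m_1(E)\geq(m+1)\cdot m_2(E).
\]
Let $t_i$ be a local equation of $\wt c_i^{\,-1}(\wt Z)$ on $W$. By this inequality, the functions $t_1/t_2$ and $t_1^m/t_2^{m+1}$ are regular on the normalization, so they are integral over $\cO_W$. They are also regular on $C_U$, where $t_2$ is invertible. By the construction of $\wt C$, they lie in $\cO_W$. Thus the restriction of $\wt c$ to $W$ is contracting near $\wt Z$. \qed
\end{Emp}

\section{Bound on multipliers}\label{S:bound}

This section contains the proof of Theorem \ref{T:bound}. Until \ref{E:end}, the field $k$ is algebraically closed, and $K\supset k$ is an algebraically closed field with a valuation $v$ and valuation ring $\cO$. For $x\in\PP^N(K)$, let $\dim x$ be the transcendence degree of $k(x)$ over $k$. For a field $L$ with $k\subset L\subset K$, let $\deg_Lx$ be the degree of the Zariski closure of $x$ in $\PP^N_L$.

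\subsection{A \L ojasiewicz inequality}

\begin{Lem}\label{L:loj}
Let $x\in\cO^N$, and let $g\in K$ be algebraic over $k(x)$, with $0<v(g)<\infty$. Then the Zariski closure of $x$ in $\Aff^N_k$ has a $K$-point $x'$ such that
\[
\dim x'<\dim x\qquad\text{and}\qquad v(x'-x)\geq v(g)/\deg_{k(g)}x.
\]
\end{Lem}

\begin{proof}
Put $s=\dim x$, $\delta=\deg_{k(g)}x$ and $\theta=v(g)/\delta$. The element $g$ is transcendental over $k$, so $s\geq1$. Let $W\subset\PP^N\times\Aff^1$ be the closure of $(x,g)$ over $k$. It has dimension $s$, and its generic fiber over $\Aff^1$ has degree $\delta$. Its fiber $S\subset\PP^N$ over $0$ has dimension $s-1$ and lies in the closure of $x$. So it suffices to find $x'\in S(K)\cap K^N$ with $v(x'-x)\geq\theta$.

First we choose a projection. Take $a\in K$ with $a^\delta=g$, and let $\alpha$ be the automorphism of $\PP^N_K$ extending $y\mapsto(y-x)/a$. It fixes the hyperplane at infinity $H_\infty=\{T_0=0\}$ pointwise. Let $\ov S$ be the special fiber of the schematic closure of $\alpha(S_K)$ in $\PP^N_\cO$. By flatness it has dimension $s-1$. Since $k$ is infinite, there are linear forms $l_1,\dots,l_s\in k[T_1,\dots,T_N]$ with no common zero on $\ov S\cap H_\infty$. Write $l=(l_1,\dots,l_s)$.

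If $x'\in S(K)\cap K^N$ and $v(x'-x)<\theta$, then $\alpha(x')$ reduces to a point of $\ov S\cap H_\infty$, and therefore $v(l(x'-x))=v(x'-x)<\theta$. So it suffices to find $x'\in S(K)\cap K^N$ with $v(l(x')-l(x))\geq\theta$.

The $k$-points of $S\cap H_\infty$ lie on $\ov S$. Hence the center of the projection $\psi=(T_0:l_1:\dots:l_s)$ misses $S$, and so it misses all fibers of $W$ over an open neighborhood $O$ of $0\in\Aff^1$. Thus $\psi$ induces a finite map $W|_O\to\PP^s\times O$. Its image is an irreducible hypersurface. The generic fiber of this hypersurface has degree at most $\delta$, and its fiber over $0$ is the set $\psi(S)$.

Let $P\in k[Y_1,\dots,Y_s,G]$ be an irreducible equation of the affine part of this hypersurface, and put $P_0=P(Y,0)$. Then $P_0$ is non-zero of degree at most $\delta$, and its zero set in $K^s$ is $l(S(K)\cap K^N)$. Since $P(l(x),g)=0$ and $l(x)\in\cO^s$, we have $v(P_0(l(x)))\geq v(g)$.

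Choose $e\in k^s$ at which the leading form of $P_0$ is non-zero. Then $P_0(l(x)+Te)$ is a polynomial in $T$ of degree at most $\delta$ with leading coefficient in $k^\times$. The values of its roots add up to at least $v(g)>0$, so it has a root $t$ with $v(t)\geq\theta$. Writing $l(x)+te=l(x')$ with $x'\in S(K)\cap K^N$, we get the required point.
\end{proof}

\subsection{Pullback of points}

\begin{Emp}\label{E:setup}{\bf Setting.}
Let $\Gamma$ be an integral projective $k$-scheme of dimension $r$ with two morphisms $p_1,p_2:\Gamma\to\PP^N$. Let $\Gamma^0\subset\Gamma$ be a non-empty open subset on which $p_2$ is quasi-finite. Let $H_i$ be the pullback of the hyperplane class under $p_i$, and put $d_j=(\Gamma\cdot H_1^jH_2^{r-j})$. Note that $d_0\geq1$.
\end{Emp}

\begin{Lem}\label{L:bez}
Let $\gamma\in\Gamma^0(K)$, let $L$ be a field with $k\subset L\subset K$, and let $A\subset\Gamma_L$ be the closure of $\gamma$. Put $j=\dim A$. Then
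\[
(A\cdot H_1^j)\le d_j\cdot\deg_Lp_2(\gamma).
\]
\end{Lem}

\begin{proof}
Let $h:\Gamma\to\PP^r$ be the composition of $p_2$ with a finite linear projection $p_2(\Gamma)\to\PP^r$. It is quasi-finite on $\Gamma^0$. Hence $A':=h(A)\subset\PP^r_L$ has dimension $j$, and $A$ is an irreducible component of $h^{-1}(A')$. Also $\deg A'\le\deg_Lp_2(\gamma)$.

Intersect $\Gamma_L\times_LA'\to\PP^r_L\times_L\PP^r_L$ with the diagonal. This gives a class of $j$-cycles on $h^{-1}(A')$, whose image on $\Gamma_L$ is $\deg A'\cdot H_2^{r-j}$. The class is a sum of contributions of the components of the normal cone. The proper component $A$ contributes a positive integral multiple of $[A]$ \cite[Prop.~7.1]{Ful}. The normal bundle of the diagonal is generated by global sections. So every other contribution is represented, over $\ov L$, by a non-negative cycle \cite[Thm.~12.1(a)]{Ful}. Since $H_1$ is nef, intersecting with $H_1^j$ gives $(A\cdot H_1^j)\le d_j\deg A'$.
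\end{proof}

\begin{Lem}\label{L:lift}
Let $\gamma\in\Gamma^0(K)$ be such that $z=p_1(\gamma)$ and $z'=p_2(\gamma)$ lie in $\cO^N$. Let $Y$ and $Y'$ be their closures in $\Aff^N_k$. There is a real number $M$ with the following property. For every $x'\in Y'(K)$ with $v(x'-z')>M$, there is $\gamma'\in\Gamma^0(K)$ such that $p_2(\gamma')=x'$, $p_1(\gamma')\in Y(K)$ and
\[
v(p_1(\gamma')-z)\geq\big(v(x'-z')-M\big)/d_0.
\]
\end{Lem}

\begin{proof}
By Lemma \ref{L:bez} for $L=k(z')$, the degree $e=[k(\gamma):k(z')]$ is at most $d_0$. Let $\Theta$ be the closure of $\gamma$ in $\Gamma^0\cap p_1^{-1}(\Aff^N)\cap p_2^{-1}(\Aff^N)$. Then $p_1(\Theta)\subset Y$. There is a polynomial $h$ over $k$ with $h(z')\neq0$, such that $p_2:\Theta\to Y'$ is finite and locally free of rank $e$ over $\{h\neq0\}$.

Let $S_1,\dots,S_N$ be indeterminates. Extend scalars to $K$, and let $\Psi$ be the norm of $\sum_iS_i(p_1^*T_i-z_i)$ along this map. It is a form in the $S_i$ with coefficients in $K[Y'][h^{-1}]$. If $h(x')\neq0$, and $\gamma_1,\dots,\gamma_e$ are the points of $\Theta$ over $x'$ listed with multiplicity, then
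\[
\Psi(x')=\prod_{\nu=1}^e\ \sum_{i=1}^NS_i\cdot(p_1(\gamma_\nu)-z)_i.
\]
In particular $\Psi(z')=0$. So each coefficient of $\Psi$ is a polynomial vanishing at $z'$, divided by a power of $h$. Moreover, $v(h(x'))=v(h(z'))$ when $v(x'-z')>v(h(z'))$. Hence there is $M\geq v(h(z'))$ such that, whenever $v(x'-z')>M$, all coefficients of $\Psi(x')$ have value at least $v(x'-z')-M$. By Gauss's lemma,
\[
\sum_{\nu=1}^ev(p_1(\gamma_\nu)-z)\geq v(x'-z')-M>0.
\]
Since $e\le d_0$, one of the $\gamma_\nu$ satisfies the required inequality.
\end{proof}

\subsection{Proof of Theorem \ref{T:bound}}

\begin{Prop}\label{P:sigma}
In the situation of \ref{E:setup}, let $\sigma$ be an automorphism of $K$ with $\sigma(k)=k$ and $v\circ\sigma=\rho\cdot v$, where $\rho>0$. Let $\gamma\in\Gamma^0(K)$ and $z=p_1(\gamma)$. Suppose that $p_2(\gamma)=\sigma(z)$, and that $v$ is non-trivial on $k(z)$. Then $r\geq1$ and $\rho\le\max_{0\le j<r}d_j$.
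\end{Prop}

\begin{proof}
We have $r\geq\dim z\geq1$. Suppose that $\rho>d:=\max_{0\le j<r}d_j$. After permuting the homogeneous coordinates, we may assume that $z\in\cO^N$. Then also $\sigma(z)\in\cO^N$. Let $Y$, $Y'$ and $M$ be as in Lemma \ref{L:lift}. The automorphism $\sigma$, acting on coordinates, maps $Y(K)$ to $Y'(K)$. It satisfies $\dim\sigma(x)=\dim x$ and $\deg_{\sigma(L)}\sigma(x)=\deg_Lx$.

Choose a polynomial $P$ over $k$ with $0<v(P(z))<\infty$. Since $\rho>d_0$, we can choose a real number $R>v(P(z))$ with $\rho R-M\geq d_0R$. Put
\[
\mathcal B=\{x\in Y(K)\mid v(x-z)\geq R\}\subset\cO^N.
\]
For $x\in\mathcal B$ we have $v(P(x))=v(P(z))$, so $\dim x\geq1$. Choose $x_0\in\mathcal B$ with $s:=\dim x_0$ as small as possible. Then $1\le s\le r$.

We define points $x_m\in\mathcal B$ inductively. Given $x_m$, we have $v(\sigma(x_m)-\sigma(z))\geq\rho R$. So Lemma \ref{L:lift} gives $\gamma_m\in\Gamma^0(K)$ with
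\[
p_2(\gamma_m)=\sigma(x_m),\qquad x_{m+1}:=p_1(\gamma_m)\in\mathcal B.
\]
The field $k(\gamma_m)$ is algebraic over $k(\sigma(x_m))$, so $\dim x_{m+1}\le\dim x_m$. By minimality, $\dim x_m=s$ for all $m$. Therefore $k(x_{m+1})$, $k(\gamma_m)$ and $k(\sigma(x_m))$ have the same algebraic closure in $K$.

Put $g_m=\sigma^m(P(x_0))$. Then $v(g_m)=\rho^mv(P(z))$, and by induction $g_m$ is algebraic over $k(x_m)$. Put $\delta_m=\deg_{k(g_m)}x_m$. Over $L=k(g_{m+1})$, the closure $A$ of $\gamma_m$ and the closure of $x_{m+1}$ both have dimension $s-1$. By the projection formula and Lemma \ref{L:bez},
\[
\delta_{m+1}\le(A\cdot H_1^{s-1})\le d_{s-1}\cdot\deg_L\sigma(x_m)=d_{s-1}\,\delta_m\le d\,\delta_m.
\]
Hence $v(g_m)/\delta_m\geq(\rho/d)^m\,v(g_0)/\delta_0$, which exceeds $R$ for large $m$. For such $m$, Lemma \ref{L:loj} applied to $x_m$ and $g_m$ gives $x'\in Y(K)$ with $v(x'-x_m)\geq R$ and $\dim x'<s$. Then $x'\in\mathcal B$, contrary to the choice of $s$.
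\end{proof}

\begin{Emp}\label{E:end}{\bf End of the proof of Theorem \ref{T:bound}.}
Now let $k$ be arbitrary, and let $(\xi,v)$ be an eigenvaluation of $b$ with multiplier $\rho$. Let $K$ be an algebraic closure of $k(\xi)$, extend $v$ to $K$, and let $\ov k$ be the algebraic closure of $k$ in $K$.

The maps $b_1$ and $b_2$ give two embeddings $\iota_1,\iota_2:k(\eta)\to K$. Since $b_2$ is quasi-finite, $K$ is algebraic over the image of $\iota_2$. Comparing transcendence degrees, we see that it is also algebraic over the image of $\iota_1$. So there is a $k$-automorphism $\sigma$ of $K$ with $\sigma\iota_1=\iota_2$. The valuations $\rho^{-1}v\circ\sigma$ and $v$ agree on $\iota_1(k(\eta))$, so they are conjugate under an automorphism of $K$ fixing this subfield. Composing $\sigma$ with it, we arrange that $v\circ\sigma=\rho\cdot v$. Clearly $\sigma(\ov k)=\ov k$.

Let $y\in B(K)$ be the point defined by $\xi$, and $z=b_1(y)$. Then $b_2(y)=\sigma(z)$, and $v$ is non-trivial on $\ov k(z)$. Since $b$ is defined over $k$, the tuple $(y,\sigma(y),\dots,\sigma^{m-1}(y))$ is a $K$-point of $B_m$, with image $(z,\sigma^m(z))$.

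Let $B'$ be the normalization of an irreducible component of $(B_m)_{\ov k}$ containing this point, and let $\Gamma$ be the normalization of the closure of its image in $\PP^N\times\PP^N$. The map $B'\to\Gamma$ is a dominant quasi-finite map of integral schemes with normal target, so it is open. On its image $\Gamma^0$ the projection $p_2$ is quasi-finite, because the second component of $b^m$ is. Our point lifts to $B'(K)$, and so gives $\gamma\in\Gamma^0(K)$ with $p_1(\gamma)=z$ and $p_2(\gamma)=\sigma^m(z)$. Proposition \ref{P:sigma}, applied over $\ov k$ to $\sigma^m$, now gives $\rho^m\le d(b^m)$. \qed
\end{Emp}

\end{document}
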